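\documentclass[leqno,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{colon}{}{}{\itshape}{}{\bfseries}{:}{ }{}
\newtheoremstyle{colonrm}{}{}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Sa}[Le]{Proposition}
\newtheorem{Th}[Le]{Theorem}
\theoremstyle{colonrm}
\newtheorem{De}[Le]{Definition}
\newenvironment{Bw}{\par\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\proj}{proj}

\begin{document}

\title{Homology growth of arithmetic groups\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, below the global rank, the Betti numbers over any field of an arithmetic group in positive characteristic grow sublinearly along every Farber sequence, and we bound the torsion. For $\SL_n(\Fq[t])$, $n\geq 3$, the torsion grows subexponentially up to degree $n-2$, and we determine the growth of the Betti numbers in all degrees over every field in which $q$ is invertible.
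\end{abstract}

\section{Introduction}

The study of homology growth began with the approximation theorem of W.~L\"uck \cite{Lu94}. It says that the rational Betti numbers in a residual tower of finite coverings of a finite complex, divided by the degrees of the coverings, converge to the $\ell^2$-Betti numbers. The corresponding problems for Betti numbers over finite fields and for the torsion in integral homology are open for most groups of interest (see \cite{Lu16,BV13}). The answer can depend on the field, as was shown in \cite{AOS21}.

For lattices of higher rank one expects all these invariants to vanish in low degrees. After work on degree one in \cite{AGN17}, Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved this for arithmetic groups over number fields in all degrees below the rational rank. For $\SL_n(\Z)$ these are the degrees up to $n-2$. They let the group act on its rational Tits building and rebuild finite classifying spaces of the stabilizers, starting from finitely generated nilpotent normal subgroups. Over a function field these normal subgroups are infinitely generated torsion groups, and the stabilizers need not be finitely generated. The present paper solves the problem for function fields.

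For a group $\Lambda$ and a field $F$ we put $b_k(\Lambda;F):=\dim_F H_k(\Lambda;F)$. We write $t_k(\Lambda)$ for the logarithm of the order of the torsion subgroup of $H_k(\Lambda;\Z)$. Farber sequences are defined in Section~\ref{prel}; any descending chain of normal subgroups of finite index with trivial intersection is one.

\smallskip
\noindent{\bf Main result:} \emph{Let $G$ be a connected, absolutely almost simple group of $K$-rank $r\geq2$ over a global function field $K$ of characteristic $p$. Let $S$ be a finite non-empty set of places and let $d$ be the sum of the local ranks of $G$ at these places. Let $\Gamma\leq G(K)$ be $S$-arithmetic, let $(\Lambda_i)$ be a Farber sequence in $\Gamma$ and let $F$ be any field.
\begin{itemize}
\item[{\rm a)}] We have $b_k(\Lambda_i;F)=o([\Gamma:\Lambda_i])$ for all $k\leq r-1$.
\item[{\rm b)}] We have $t_k(\Lambda_i)=o([\Gamma:\Lambda_i])$ for all $k\leq r-2$, and also for $k=r-1$ if $d>r$.
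\item[{\rm c)}] Suppose that $\Gamma=G(\Fq[t])$, where $G$ is a simply connected, simply laced Chevalley group whose Weyl group has degrees $e_1,\ldots,e_r$. Then $t_{r-1}(\Lambda_i)=o([\Gamma:\Lambda_i])$ as well. If the characteristic of $F$ is not $p$, then
$$\lim_{i\to\infty}\frac{b_k(\Lambda_i;F)}{[\Gamma:\Lambda_i]}=
\begin{cases}\prod_{j=1}^r(q^{e_j}-1)^{-1}&\text{if }k=r,\\ 0&\text{if }k\neq r.\end{cases}$$
\end{itemize}}

In Part a) the field $F$ may have characteristic $p$, and the torsion in Parts b) and c) includes the $p$-torsion. Part c) needs a separate argument, because $G(\Fq[t])$ is not of type $FP_r$. The basic example reads as follows.

\smallskip
\noindent{\bf Corollary:} \emph{Let $n\geq3$ and let $(\Lambda_i)$ be a Farber sequence in $\SL_n(\Fq[t])$. In each degree $k\leq n-2$, the Betti numbers over any field and the numbers $t_k(\Lambda_i)$ are sublinear in the index. Over a field in which $q$ is invertible, the normalized Betti numbers converge to $\prod_{j=2}^n(q^j-1)^{-1}$ in degree $n-1$, and to $0$ in every other degree.}

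\subsection*{Some remarks on earlier work}

Over $\Q$, Part a) was known: by Harder \cite{Ha77}, the rational cohomology of these groups is concentrated in the degrees $0$ and $d$. In degree one the congruence subgroup property, where it is available, gives direct access to the homology. To our knowledge, the statements about finite fields and about torsion in higher degrees are new.

The principle that infinite amenable subgroups force vanishing is due to Cheeger and Gromov \cite{CG86} in the case of $\ell^2$-Betti numbers. Versions for homology growth, under various additional hypotheses, are in \cite{Lu13,Sa16,KKN17,ABFG,LLMSU}. Our version is Proposition~\ref{small}. It requires neither a cocompact action nor any finiteness property of the stabilizers. Its proof uses Broder's minimum trick \cite{Br97} in place of the tilings of Ornstein and Weiss \cite{OW87}.

\subsubsection*{Kac--Moody groups}

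The group $G(\Fq[t])$ is commensurable with a Borel subgroup of an affine Kac--Moody group. For other Kac--Moody types there is no rational Tits building, but one can use a codistance in the sense of \cite{DMV12} instead. A Coxeter system is \emph{$n$-spherical} if any $n$ or fewer of its generators generate a finite group.

\smallskip
\noindent{\bf Supplement:} \emph{Let $\mathcal B$ be a building of finite rank whose Weyl group is infinite and $n$-spherical. Let $\Gamma$ act on $\mathcal B$ with finite chamber stabilizers, preserving types and a codistance. Suppose that $\sum|\Gamma_x|^{-1}<\infty$, where $x$ runs over representatives of the orbits of chambers. If $\Gamma$ is of type $F_k$ with $1\leq k\leq n-1$, then for every Farber sequence $(\Lambda_i)$ and every field $F$ we have $b_j(\Lambda_i;F)=o([\Gamma:\Lambda_i])$ for $j\leq k$, and $t_j(\Lambda_i)=o([\Gamma:\Lambda_i])$ for $j<k$.}

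\subsection*{Content}

Section~\ref{prel} fixes notation and states the known results that we use. In Section~\ref{lab} we compress the low skeleta of classifying spaces and obtain Parts a) and b). Section~\ref{cod} contains the proof of the supplement. In Section~\ref{cusp} we bound the homology carried by the cusp of $G(\Fq[t])$, uniformly over all subgroups of finite index. This bound is applied in Section~\ref{short}, where Part c) is proved. The last section discusses the hypotheses and the cases which remain open.

\section{Preliminaries}\label{prel}

\subsection*{Farber sequences}

Let $\Lambda$ be a subgroup of finite index in a group $\Gamma$. A subset of $\Gamma$ is \emph{$\Lambda$-separated} if it maps injectively to $\Lambda\bs\Gamma$. A sequence $(\Lambda_i)$ of subgroups of finite index is a \emph{Farber sequence} if, for each $\gamma\neq1$, the proportion of cosets $\Lambda_ig$ with $g\gamma g^{-1}\in\Lambda_i$ tends to $0$. Equivalently, for each finite $D\subset\Gamma$, the proportion of cosets $\Lambda_ig$ for which $gD$ is $\Lambda_i$-separated tends to $1$.

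\subsection*{Torsion}

The \emph{norm} $\|z\|$ of a vector or of a chain is the sum of the absolute values of its coefficients. The next lemma is a form of Gabber's bound (see \cite{So99}).

\begin{Le}\label{gabber}
Let $L\leq\Z^m$ and let $z_1,\ldots,z_\rho\in L$ be a basis of $L\otimes\Q$. Then the torsion subgroup of $\Z^m/L$ has order at most $\prod\|z_l\|$.
\end{Le}
\begin{Bw}
The torsion subgroup is $L'/L$, where $L':=\Z^m\cap(L\otimes\Q)$. In its real span, $L'$ has covolume at least $1$. The lattice spanned by the $z_l$ has covolume at most $\prod\|z_l\|$, by Hadamard's inequality.
\end{Bw}

\subsection*{Arithmetic groups}

The following is the Rank Theorem of Bux, K\"ohl and Witzel. Note that $d\geq r$.

\begin{Th}[see \cite{BKW13}]\label{rank}
A group $\Gamma$ as in the main result is of type $F_{d-1}$ and not of type $FP_d$.
\end{Th}

\subsection*{Chevalley groups over polynomial rings}

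Let $G$ be a simply connected, almost simple Chevalley group of rank $r$, with maximal torus $T$, simple roots $\alpha_1,\ldots,\alpha_r$ and root elements $x_\alpha(a)$. Put $\cO:=\Fq[t]$ and $\Gamma:=G(\cO)$. Let $X$ be the Bruhat--Tits building of $G$ over $\Fq((t^{-1}))$. It is contractible of dimension $r$, and $\Gamma$ acts on it preserving types. Let $Q$ be the sector of the standard apartment on which all $\alpha_j$ are non-negative.

\begin{Th}[see \cite{So79}]\label{soule}
Each $\Gamma$-orbit in $X$ meets $Q$ in exactly one point. The stabilizer of $x\in Q$ is $\Gamma_x=L_x\ltimes U_x$. Here $L_x\leq G(\Fq)$ is generated by $T(\Fq)$ and the groups $x_\alpha(\Fq)$ with $\alpha(x)=0$, and $U_x$ is the finite $p$-group generated by the $x_\alpha(a)$ with $\alpha(x)>0$ and $\deg a\leq\alpha(x)$.
\end{Th}

For an integer $h\geq1$ we put
$$X_h:=\Gamma\cdot\{x\in Q\mid \alpha_j(x)\leq h\text{ for all }j\}.$$
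This is a subcomplex of $X$ with $O(h^r)$ orbits of simplices. We also need the filtration by which Theorem~\ref{rank} is proved in this case.

\begin{Th}[see {\cite[Chapter 2]{Wi14}}]\label{morse}
The barycentric subdivision of $X$ is the union of a strictly increasing sequence of full, $\Gamma$-invariant, cocompact subcomplexes $Y_0\subset Y_1\subset\ldots$ with the following properties.
\begin{itemize}
\item[{\rm a)}] For $l\geq1$, the vertices of $Y_l$ outside $Y_{l-1}$ are pairwise non-adjacent, and their links in $Y_l$ are $(r-2)$-connected.
\item[{\rm b)}] There is an integer $C$ such that, for every large $h$, some $Y_l$ satisfies $X_h\subset Y_l\subset X_{Ch}$.
\end{itemize}
\end{Th}

The $Y_l$ are the sublevel complexes of the Morse function constructed there, and a) is the statement about its descending links. Property b) holds because the leading term of that function differs by a bounded amount from the distance to the orbit of the tip of $Q$.

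The following value of the Euler characteristic is well known.

\begin{Le}\label{euler}
The sum of $(-1)^{\dim\sigma}/|\Gamma_\sigma|$ over all simplices $\sigma$ of $Q$ converges absolutely to $(-1)^r\prod_j(q^{e_j}-1)^{-1}$.
\end{Le}
\begin{Bw}
Let $W(z)$, $W_J(z)$ and $W_0(z)$ be the growth series of the affine Weyl group, of its parabolic subgroups and of the finite Weyl group, viewed as rational functions. The stabilizer of a suitable chamber of the twin of $X$ has index $W_0(q)$ in $\Gamma$. Its orbits on the chambers of $X$ correspond to the elements $w$ of the affine Weyl group, with stabilizers of order $(q-1)^rq^{l(w)}$ (see \cite{AB08}). So the sum of $1/|\Gamma_\sigma|$ over the chambers of $Q$ is $W(q^{-1})/((q-1)^rW_0(q))$. For the simplices of cotype $J$ this number has to be divided by $W_J(q)$. Now use the identities
$$\sum_{J\text{ proper}}\frac{(-1)^{r-|J|}}{W_J(q)}=\frac1{W(q)},\qquad W(q^{-1})=(-1)^rW(q)$$
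and $(q-1)^rW_0(q)=\prod_j(q^{e_j}-1)$, for which we refer to \cite{Se71}.
\end{Bw}

\section{Small labellings}\label{lab}

In this section $k\geq1$ and $\Gamma$ is a group of type $F_k$.

There is a $(k-1)$-connected simplicial complex of dimension at most $k$ on whose simplices $\Gamma$ acts freely with finitely many orbits. We call the barycentric subdivision $E$ of such a complex a \emph{$k$-model} of $\Gamma$. The vertices of each simplex of $E$ are ordered by dimension. We write $\cZ(E)$ for the group of integral $k$-cycles of $E$.

Let $\Lambda\leq\Gamma$ have finite index. The semi-simplicial set whose $j$-simplices are the elements of $\Gamma^{j+1}$ is contractible, and $\Lambda$ acts freely on it. The quotient $B\Lambda$ is therefore a classifying space of $\Lambda$.

\begin{De}
A \emph{$\Lambda$-labelling} of a $k$-model $E$ is a $\Lambda$-equivariant map $c$ from the vertices of $E$ to $\Gamma$. It induces maps $E\to\Lambda\bs E\to B\Lambda$. The \emph{size} $|c|$ is the number of simplices in their image.
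\end{De}

\begin{Le}\label{bounds}
Let $c$ be a $\Lambda$-labelling of a $k$-model $E$.
\begin{itemize}
\item[{\rm a)}] We have $b_j(\Lambda;F)\leq|c|$ for $j\leq k$ and every field $F$.
\item[{\rm b)}] We have $t_j(\Lambda)\leq|c|\log(j+2)$ for $j<k$.
\item[{\rm c)}] Let $L$ be the image of $\cZ(E)$ in $C_k(B\Lambda)$. If $z_1,\ldots,z_\rho\in\cZ(E)$ map to a basis of $L\otimes\Q$, then $\rho\leq|c|$ and $t_k(\Lambda)\leq\sum\log\|z_l\|$.
\end{itemize}
\end{Le}
\begin{Bw}
As $E$ is $(k-1)$-connected, the map $\Lambda\bs E\to B\Lambda$ is bijective on $H_j$ for $j<k$ and surjective on $H_k$, for all coefficients. Over $\Z$, its kernel on $H_k$ is the image of $\cZ(E)$. The map factors through its image $Y$, and this gives a).

For $j<k$ it follows that $H_j(\Lambda;\Z)$ embeds in $H_j(Y;\Z)\leq C_j(Y)/\partial C_{j+1}(Y)$. The boundary of a $(j+1)$-simplex has norm at most $j+2$, so Lemma~\ref{gabber} gives b).

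The elements of $L$ are boundaries in $B\Lambda$. So a $k$-cycle of $\Lambda\bs E$ maps into $L$ if and only if it comes from $\cZ(E)$. Hence $H_k(\Lambda;\Z)$ embeds in $C_k(Y)/L$. Since $E\to Y$ does not increase norms, Lemma~\ref{gabber} gives c).
\end{Bw}

We will use the following standard fact twice. If $\Gamma$ acts on a $(k-1)$-connected simplicial complex $\Delta$, then there is an equivariant simplicial map from some $k$-model to $\Delta$. Indeed, one builds an equivariant continuous map skeleton by skeleton, subdivides, and chooses a simplicial approximation on representatives of the orbits of vertices.

\begin{Sa}\label{small}
Let $\Gamma$ act on a $(k-1)$-connected simplicial complex $\Delta$. Suppose that an infinite subgroup $A_y\leq\Gamma$ is given for each vertex $y$, such that
\begin{itemize}
\item[{\rm (eq)}] $A_{gy}=gA_yg^{-1}$ for all $g\in\Gamma$, and
\item[{\rm (am)}] for each simplex of $\Delta$, the groups belonging to its vertices generate an amenable group.
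\end{itemize}
Then there is a $k$-model $E$ such that every Farber sequence $(\Lambda_i)$ admits $\Lambda_i$-labellings $c_i$ of $E$ with $|c_i|=o([\Gamma:\Lambda_i])$.
\end{Sa}
\begin{Bw}
Choose a $k$-model $E_0$ and an equivariant simplicial map $\varphi:E_0\to\Delta$. Let $E$ be the barycentric subdivision of $E_0$. Its vertices are the simplices of $E_0$ and its simplices are the flags of $E_0$. Let $\nu$ be the number of $\Gamma$-orbits of flags. Fix an integer $m\geq1$. It suffices to find labellings of size at most $(2/m+o(1))\nu[\Gamma:\Lambda_i]$, because $E$ does not depend on $m$.

For each vertex $v$ of $E_0$ choose a set $\Theta_v\subset A_{\varphi(v)}$ of $m$ elements containing $1$, in such a way that $\Theta_{gv}=g\Theta_vg^{-1}$. Put $\varepsilon:=1/((k+1)m^2)$. By (am) and F\o lner's criterion, for each simplex $\sigma$ of $E_0$ there is a finite non-empty set $D_\sigma\subset\Gamma$ with
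$$|aD_\sigma\,\triangle\,D_\sigma|\leq\varepsilon|D_\sigma|\qquad\text{for all }v\in\sigma\text{ and }a\in\Theta_v.$$
As $\Gamma$ acts freely on the simplices, we may assume that $D_{g\sigma}=gD_\sigma$. For each flag $\tau=(\sigma_0\subset\ldots\subset\sigma_j)$ we choose, equivariantly, a vertex $v$ of $\sigma_0$ and put $\Theta_\tau:=\Theta_v$.

Let $\Lambda=\Lambda_i$ and choose a linear order on $\Lambda\bs\Gamma$ uniformly at random. If $D_\sigma$ is $\Lambda$-separated, let $c(\sigma)$ be the element of $D_\sigma$ whose coset is least. This rule is $\Lambda$-equivariant, and we extend it arbitrarily to a $\Lambda$-labelling $c$ of $E$.

Call the flag $\tau$ \emph{regular} if the $m$ flags $a\tau$, $a\in\Theta_\tau$, lie in distinct $\Lambda$-orbits and each of the sets $\Theta_\tau D_{\sigma_l}$ is $\Lambda$-separated. For a fixed $\tau$, the flag $g\tau$ is regular as soon as $g\Theta_\tau$ and the sets $g\Theta_\tau D_{\sigma_l}$ are $\Lambda$-separated. Hence, among the $\nu[\Gamma:\Lambda]$ orbits of flags under $\Lambda$, the proportion of irregular ones tends to $0$ with $i$.

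Call a regular flag $\tau$ \emph{stable} if $c(a\sigma_l)=c(\sigma_l)$ for all $l$ and all $a\in\Theta_\tau$. This is a property of its $\Lambda$-orbit. For regular $\tau$, the set $D_{\sigma_l}\cup aD_{\sigma_l}$ is $\Lambda$-separated, so its least element is uniformly distributed in it. If this element lies in $D_{\sigma_l}\cap aD_{\sigma_l}$, then $c(a\sigma_l)=c(\sigma_l)$. So each of these equalities fails with probability at most $\varepsilon$, and $\tau$ is unstable with probability at most $(k+1)m\varepsilon=1/m$. We fix an order for which at most $\nu[\Gamma:\Lambda]/m$ orbits are regular and unstable.

The image in $B\Lambda$ of a stable flag $\tau$ is also the image of the $m$ distinct orbits $\Lambda a\tau$. Thus the stable flags have at most $\nu[\Gamma:\Lambda]/m$ images. Adding the unstable and the irregular orbits gives the required bound.
\end{Bw}

\subsection*{Proof of Parts a) and b) of the main result}

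Put $k:=r-1$. The group $\Gamma$ is of type $F_k$ by Theorem~\ref{rank}. Let $\Delta$ be the spherical building of $G$ over $K$. It is $(k-1)$-connected by the Solomon--Tits theorem. A vertex $y$ is a maximal parabolic $K$-subgroup, and we let $A_y$ be the intersection of $\Gamma$ with its unipotent radical. This radical contains a $K$-subgroup isomorphic to the additive group, and $\Gamma$ contains a subgroup of finite index of a non-zero ideal of $S$-integers in it. So $A_y$ is infinite.

Condition (eq) is clear. The groups belonging to the vertices of a simplex lie in the unipotent radical of the corresponding parabolic subgroup, which is nilpotent. So (am) holds, and Proposition~\ref{small} applies. Parts a) and b) of Lemma~\ref{bounds} give all the assertions except the one about $t_{r-1}$.

If $d>r$, then $\Gamma$ is of type $F_{k+1}$, and hence $\cZ(E)$ is a finitely generated $\Z\Gamma$-module. As an abelian group it is then generated by cycles of bounded norm. Part c) of Lemma~\ref{bounds} gives $t_k(\Lambda_i)=O(|c_i|)$. \hfill$\Box$

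\section{Codistances}\label{cod}

In this section $\mathcal B$ is a building of type $(W,I)$, where $I$ is finite, $W$ is infinite and $(W,I)$ is $n$-spherical with $n\geq2$.

\begin{De}[see \cite{DMV12}]
A \emph{codistance} is a map $f$ from the chambers of $\mathcal B$ to $W$ with the following property. On each panel, of type $s$ say, the values of $f$ lie in a single coset $\{w,ws\}$, and the longer element of that coset is taken exactly once.
\end{De}

Let $f$ be a codistance and let $R_J(x)$ denote the $J$-residue of a chamber $x$. We need two facts from \cite[Lemma 3.2 and Proposition 3.3]{DMV12}. First, $f(R_J(x))=f(x)W_J$. Secondly, on a spherical residue $R$ the length of $f$ attains its maximum at a unique chamber $\proj_Rf$. We call this maximum the \emph{height} of $R$.

Let $\cX_m$ be the order complex of the spherical residues of height at least $m$, ordered by inclusion; chambers count as residues. Then $\cX_0$ is the Davis realization of $\mathcal B$, which is contractible \cite{Da98}. The next proof is the usual argument of attaching one chamber at a time, carried out in the order of decreasing codistance.

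\begin{Le}\label{deep}
Each $\cX_m$ is $(n-2)$-connected.
\end{Le}
\begin{Bw}
For a chamber $x$ of height $m$, let $K_x\subset\cX_m$ be the subcomplex spanned by the spherical residues containing $x$. It is a cone. A simplex of $\cX_m$ outside $\cX_{m+1}$ has a least element $R$ of height $m$, and so it lies in $K_x$ for $x=\proj_Rf$. By the uniqueness of projections, two distinct $K_x$ meet only inside $\cX_{m+1}$.

Let $D$ be the set of all $s\in I$ with $l(f(x)s)<l(f(x))$. Since $W$ is infinite, $D\neq I$. The residue $R_J(x)$ has height $m$ if and only if $J\subset D$. Hence $K_x\cap\cX_{m+1}$ is the order complex of the spherical sets $J\not\subset D$. The map $J\mapsto J\setminus D$ is a homotopy equivalence onto the poset of non-empty spherical subsets of $I\setminus D$. These subsets form a subcomplex of the simplex on $I\setminus D$ containing its $(n-1)$-skeleton. So $K_x\cap\cX_{m+1}$ is $(n-2)$-connected.

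It follows that each pair $(\cX_m,\cX_{m+1})$ is $(n-1)$-connected. Then so is $(\cX_0,\cX_m)$, and $\cX_0$ is contractible.
\end{Bw}

If $\Gamma$ acts on a simplicial complex with finite stabilizers, the \emph{covolume} of the action is $\sum|\Gamma_\sigma|^{-1}$. Here $\sigma$ runs over representatives of the orbits of simplices, and $\Gamma_\sigma$ is the pointwise stabilizer.

\begin{Le}\label{covol}
Let $\Gamma$ be of type $F_k$, $k\geq1$, and act with finite stabilizers and covolume $\varepsilon$ on a $(k-1)$-connected complex $\Delta$. Then there is a $k$-model $E$ such that every Farber sequence admits labellings of $E$ of size at most $((k+1)^{k+2}\varepsilon+o(1))[\Gamma:\Lambda_i]$.
\end{Le}
\begin{Bw}
Let $\varphi:E\to\Delta$ be an equivariant simplicial map from a $k$-model, and let $\Lambda=\Lambda_i$. Call a vertex of $\Delta$ \emph{free} if its stabilizer in $\Lambda$ is trivial. Choose a $\Lambda$-equivariant map $\psi$ from the free vertices to $\Gamma$. Let $c$ be a labelling with $c(v)=\psi(\varphi(v))$ whenever $\varphi(v)$ is free.

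By the Farber condition, only $o([\Gamma:\Lambda])$ orbits of simplices of $E$ have a vertex whose image is not free. The image in $B\Lambda$ of any other simplex is determined by the $\Lambda$-orbit of a tuple of at most $k+1$ free vertices spanning a simplex $\sigma$ of $\Delta$. A given $\sigma$ is spanned by at most $(k+1)^{k+2}$ such tuples. The $\Gamma$-orbit of each of them contains at most $[\Gamma:\Lambda]/|\Gamma_\sigma|$ free $\Lambda$-orbits.
\end{Bw}

\subsection*{Proof of the supplement}

A simplex $R_0\subset\ldots\subset R_j$ of $\cX_m$ is determined by the types of its residues and by the chamber $x:=\proj_{R_0}f$. This chamber has height at least $m$. As $\Gamma$ preserves $f$ and the types, the stabilizer of the simplex is $\Gamma_x$. So the covolume of $\cX_m$ is at most a constant multiple of a tail of the convergent series $\sum|\Gamma_x|^{-1}$, and it tends to $0$. The assertion follows from Lemmas~\ref{deep} and~\ref{covol} and Parts a) and b) of Lemma~\ref{bounds}. \hfill$\Box$

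\section{Homology of the cusp}\label{cusp}

In this section and the next, $\Gamma=G(\cO)$ is as in Part c) of the main result, and $\Lambda$ is an arbitrary subgroup of finite index. No constant depends on $\Lambda$.

Let $F$ be a field of characteristic different from $p$ and put $M:=F[\Gamma/\Lambda]$. For a root $\alpha$ we put $U_\alpha:=x_\alpha(\cO)$ and $U_\alpha(h):=\{x_\alpha(a)\mid\deg a<h\}$. The next lemma uses the action of $\SL_2$ on the characters of the plane, as in the proofs of relative property~(T) (see \cite{Bu91}).

\begin{Le}\label{root}
For every root $\alpha$ and every $h\geq1$ we have
$$\dim M^{U_\alpha(h)}-\dim M^{U_\alpha}\leq2q^{-h}[\Gamma:\Lambda].$$
\end{Le}
\begin{Bw}
Both dimensions are numbers of orbits, so we may assume that $F=\mathbf C$. As $G$ is simply laced of rank at least $2$, there is a root $\beta$ at an angle of $\pi/3$ to $\alpha$. The group $V:=U_\alpha\times U_\beta$ is isomorphic to $\cO^2$. It is normalized by $U_{\alpha-\beta}$ and $U_{\beta-\alpha}$, which together induce the natural action of $\SL_2(\cO)$ on it. Hence the multiplicity of a character of $V$ in $M$ is constant on $\SL_2(\cO)$-orbits.

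The left hand side counts, with multiplicities, the characters which are trivial on $U_\alpha(h)$ but not on $U_\alpha$. It suffices to show that these make up a proportion of at most $2q^{-h}$ of the orbit of any character $\chi$ occurring in $M$.

The kernel of the action of $V$ on $M$ is non-trivial and $\SL_2(\cO)$-invariant, so it contains $\mathfrak a\cO^2$ for a non-zero ideal $\mathfrak a$. Let $\mathfrak b$ be the largest ideal such that $\chi$ is trivial on $\mathfrak b\cO^2$, and let $q^e$ be the order of $\cO/\mathfrak b$. There is a character $\psi$ of $\cO/\mathfrak b$ such that every character of this group is $x\mapsto\psi(\xi x)$ for a unique $\xi\in\cO/\mathfrak b$. So $\chi(x,y)=\psi(\xi x+\eta y)$, and $(\xi,\eta)$ is unimodular by the maximality of $\mathfrak b$.

The group $\SL_2(\cO)$ is transitive on the unimodular pairs. Their number is at least
$$q^{2e}\prod_{\mathfrak p}\bigl(1-|\cO/\mathfrak p|^{-2}\bigr)=q^{2e}(1-q^{-1})\geq q^{2e}/2,$$
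where $\mathfrak p$ runs over all maximal ideals. If $e\leq h$, then $U_\alpha(h)$ maps onto $\cO/\mathfrak b$ and no character in the orbit is counted. If $e>h$, then exactly $q^{e-h}$ values of $\xi$ give a character trivial on $U_\alpha(h)$. So at most $q^{2e-h}$ pairs are counted.
\end{Bw}

We write $H_*^\Lambda$ for equivariant homology. Thus $H^\Lambda_*(X;F)=H_*(\Lambda;F)$.

\begin{Sa}\label{tail}
For each $k$ there is a constant $C_k$ such that, for all $h\geq1$,
$$\dim H_k^\Lambda(X,X_h;F)\leq C_k\,h^{r-1}q^{-h}\,[\Gamma:\Lambda].$$
\end{Sa}
\begin{Bw}
By Shapiro's lemma we may consider $H_k^\Gamma(X,X_h;M)$. One passes from $X_h$ to $X_{h+1}$ in $r$ steps, each of which raises the bound on one simple root $\alpha_j$ from $h$ to $h+1$. It suffices to prove the estimate for one such step $X'\subset X''$, since the proposition then follows by summing over all later steps.

The part of $Q$ added in this step is a box $Q^*$ on which $h\leq\alpha_j\leq h+1$. It has $O(h^{r-1})$ simplices. Let $Q_0^*$ be its face $\alpha_j=h$. Let $\Psi$ be the set of roots in which $\alpha_j$ has a positive coefficient, and let $N$ be generated by the $U_\alpha$ with $\alpha\in\Psi$. Let $P$ be generated by $N$, $T(\Fq)$ and the $U_\alpha$ for which this coefficient is zero. Then $N$ is a normal subgroup of $P$ whose elements have $p$-power order. By Theorem~\ref{soule} we have $\Gamma_x\leq P$ for all $x\in Q^*$. Therefore the chain complex of $(X'',X')$ is induced from that of $(Z,Z_0):=(PQ^*,PQ_0^*)$, and
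$$H_k^\Gamma(X'',X';M)=H_k^P(Z,Z_0;M).$$
As $N$ acts on $M$ through a finite $p$-group, there is a decomposition $M=M^N\oplus M'$ of $P$-modules. We treat the two summands in turn.

The space $N\bs Z$ is obtained from $P/N\times Q^*$ by identifying $(g,x)$ with $(g',x)$ whenever $g^{-1}g'$ lies in the image of $\Gamma_x$. By Theorem~\ref{soule}, this image depends only on the coordinates $\alpha_l(x)$ with $l\neq j$. Hence $N\bs Z$ is the product of $N\bs Z_0$ with an interval. The stabilizers in $N$ are finite $p$-groups, so
$$H_*^N(Z,Z_0;F)=H_*(N\bs Z,N\bs Z_0;F)=0.$$
The Hochschild--Serre spectral sequence gives $H_*^P(Z,Z_0;M^N)=0$.

Now let $\sigma$ be a simplex of $Q^*$. The normal $p$-subgroup $U_\sigma$ of $\Gamma_\sigma$ contains $U_\alpha(h)$ for all $\alpha\in\Psi$. Since $M'$ has no non-zero $N$-fixed vector, the natural map
$$(M')^{U_\sigma}\longrightarrow\bigoplus_{\alpha\in\Psi}M^{U_\alpha(h)}/M^{U_\alpha}$$
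is injective. Moreover $H_l(\Gamma_\sigma;M')=H_l(L_\sigma;(M')^{U_\sigma})$. By Lemma~\ref{root} and the bar resolution, this space has dimension at most $2|\Psi|\,|G(\Fq)|^l\,q^{-h}[\Gamma:\Lambda]$. The isotropy spectral sequence bounds $\dim H_k^P(Z,Z_0;M')$ by a sum of $O(h^{r-1})$ such terms with $l\leq k$.
\end{Bw}

\section{Short cycles}\label{short}

Put $s:=r-1$ and fix an $s$-model $E$ of $\Gamma$. The module $\cZ(E)$ is not finitely generated. We show that, in each finite quotient of $E$, its image is nevertheless almost spanned by cycles of controlled norm.

\begin{Sa}\label{span}
There are constants $a,C,h_0>0$ with the following property. Let $V$ be the subspace of $C_s(\Lambda\bs E;\Q)$ spanned by the image of $\cZ(E)$. Let $V_h$ be spanned by the images of those $z\in\cZ(E)$ with $\log\|z\|\leq ah^r$. Then, for $h\geq h_0$,
$$\dim V/V_h\leq Ch^{r-1}q^{-h}[\Gamma:\Lambda].$$
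\end{Sa}
\begin{Bw}
We use the chains of the barycentric subdivision of $X$. Since $X$ is contractible, there is an equivariant chain map $u:C_*(E)\to C_*(X)$ preserving the augmentations. After discarding finitely many terms of the filtration in Theorem~\ref{morse}, we may assume that the image of $u$ is supported in $Y_0$. Choose $h_0$ such that $Y_0\subset X_{h_0}$ and such that Part b) of that theorem holds for $h\geq h_0$.

The $\Q\Gamma$-modules $C_j(Y_0;\Q)$ are projective and $E$ is $(s-1)$-connected. So there is an equivariant chain map $v:C_*(Y_0;\Q)\to C_*(E;\Q)$ in degrees at most $s$ which preserves the augmentations. There is also an equivariant homotopy $\theta$ with $1-vu=\partial\theta+\theta\partial$ in degrees less than $s$. In degree $s$, the map $\kappa:=1-vu-\theta\partial$ takes its values in $\cZ(E)\otimes\Q$, and
\begin{equation}\label{split}
z=vu(z)+\kappa(z)\qquad\text{for all }z\in\cZ(E).
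\end{equation}
As $E$ and $Y_0$ are cocompact, fixed non-zero multiples of $v$ and $\kappa$ are integral and increase norms by a bounded factor. We use the same letters for the maps induced on the quotients by $\Lambda$.

Let $h\geq h_0$ and choose $j$ with $X_h\subset Y_j\subset X_{C'h}$, where $C'$ is the constant of Theorem~\ref{morse}. Each step of the filtration adds at least one orbit of vertices, so $j=O(h^r)$.

We claim that there is a retraction $\pi$ of the integral $s$-cycles of $Y_j$ onto those of $Y_0$ which increases norms by a factor of at most $\exp(O(h^r))$. An $s$-cycle of $Y_l$ has the form $z'+\sum y*z_y$. Here $z'$ is a chain of $Y_{l-1}$, the sum runs over the new vertices $y$, and $y*z_y$ is the cone on a reduced $(s-1)$-cycle $z_y$ of the link of $y$. These links lie in $Y_{l-1}$, are $(s-1)$-connected, and are finite complexes of bounded size. So we can choose chains $z_y'$ of the links with $\partial z_y'=z_y$, which depend linearly on $z_y$ and satisfy $\|z_y'\|\leq C''\|z_y\|$ for a constant $C''$. Replacing each $y*z_y$ by $z_y'$ is a retraction onto the cycles of $Y_{l-1}$. The composite of these $j$ retractions proves the claim.

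Let $D_h$ and $D_\infty$ be the spaces of rational $s$-cycles of $\Lambda\bs Y_0$ which bound in $\Lambda\bs X_h$ and in $\Lambda\bs X$, respectively. The stabilizers are finite, so Proposition~\ref{tail} gives
$$\dim D_\infty/D_h\leq\dim H_r^\Lambda(X,X_h;\Q)\leq C_rh^{r-1}q^{-h}[\Gamma:\Lambda].$$

The complex $C_*(Y_j,Y_0;\Q)$ consists of projective $\Q\Lambda$-modules, and it is exact in degrees less than $r$ by Theorem~\ref{morse}. Hence each relative $r$-cycle of $(\Lambda\bs Y_j,\Lambda\bs Y_0)$ lifts to one of $(Y_j,Y_0)$. So each element of $D_h$ is the image of a cycle $\partial b$ of $Y_0$, where $b$ is a rational $r$-chain of $Y_j$. Now $\partial b=\pi(\partial b)$ is a linear combination of the integral cycles $\pi(\partial\tau)$, where $\tau$ runs over the $r$-simplices of $Y_j$. These cycles have norm at most $\exp(O(h^r))$. It follows that, for a suitable constant $a$, the space $V_h$ contains both $v(D_h)$ and the image of $\kappa$.

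Finally, $u(V)\subset D_\infty$ because $X$ is contractible. By (\ref{split}) we get $V\subset v(D_\infty)+V_h$. Therefore $\dim V/V_h\leq\dim D_\infty/D_h$.
\end{Bw}

\subsection*{End of the proof of the main result}

Only Part c) is left, and we begin with the torsion. Let $E$ be the $s$-model and $c_i$ the labellings obtained from Proposition~\ref{small} in the proof of Part a). Fix $h\geq h_0$. We choose the cycles in Part c) of Lemma~\ref{bounds} greedily. First we take as many as possible with $\log\|z\|\leq ah^r$; there are at most $|c_i|$ of them. Then, for $l=h,h+1,\ldots$, we add as many as possible with $\log\|z\|\leq a(l+1)^r$. By Proposition~\ref{span}, at most $Cl^{r-1}q^{-l}[\Gamma:\Lambda_i]$ cycles are added at stage $l$. Hence
$$\frac{t_s(\Lambda_i)}{[\Gamma:\Lambda_i]}\leq\frac{ah^r|c_i|}{[\Gamma:\Lambda_i]}+aC\sum_{l\geq h}(l+1)^{2r-1}q^{-l}.$$
Letting first $i$ and then $h$ tend to infinity gives $t_{r-1}(\Lambda_i)=o([\Gamma:\Lambda_i])$.

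Now let the characteristic of $F$ be different from $p$, and fix $h$. The stabilizers of the simplices of $X_h$ have bounded order. By the Farber condition, only $o([\Gamma:\Lambda_i])$ orbits of these simplices have a non-trivial stabilizer in $\Lambda_i$. By the isotropy spectral sequence, the dimensions of $H_k^{\Lambda_i}(X_h;F)$ and $H_k(\Lambda_i\bs X_h;F)$ therefore differ by $o([\Gamma:\Lambda_i])$. Together with Proposition~\ref{tail} this yields, for each $k$,
\begin{equation}\label{compare}
\limsup_{i\to\infty}\frac{|b_k(\Lambda_i;F)-\dim H_k(\Lambda_i\bs X_h;F)|}{[\Gamma:\Lambda_i]}\leq(C_k+C_{k+1})h^{r-1}q^{-h}.
\end{equation}
As $X_h$ has dimension $r$ and $h$ is arbitrary, this settles the degrees $k>r$. The degrees $k<r$ are covered by Part a).

The Farber condition also shows that the Euler characteristic of $\Lambda_i\bs X_h$, divided by $[\Gamma:\Lambda_i]$, tends to the sum of $(-1)^{\dim\sigma}/|\Gamma_\sigma|$ over the simplices of $Q\cap X_h$. By (\ref{compare}) and Part a), the upper and lower limits of $(-1)^rb_r(\Lambda_i;F)/[\Gamma:\Lambda_i]$ are within $O(h^{r-1}q^{-h})$ of this sum. We let $h$ tend to infinity and apply Lemma~\ref{euler}. \hfill$\Box$

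\section{Remarks on the conditions in the main result}

\noindent{\bf The range of degrees:} Part c) shows that the bound $k\leq r-1$ in Part a) cannot be raised in general. If $d>r$, one expects sublinear growth of the Betti numbers in all degrees below $d$. We have not proved this for $r\leq k<d$.

\smallskip
\noindent{\bf The characteristic of $F$:} The restriction in Part c) is necessary. By \cite{Wo13}, the group $H^r(\Lambda;\mathbf F_p)$ is infinite for every residually $p$-finite subgroup $\Lambda$ of finite index in $G(\Fq[t])$.

\smallskip
\noindent{\bf The diagram and the ring:} The diagram is used only in Lemma~\ref{root}, and an estimate of the same kind for another type would extend Part c) to that type. The proof also uses the explicit fundamental domain of Theorem~\ref{soule}. For the groups with $d=r$ which are not covered by Part c), we leave the growth of $t_{r-1}$ open.

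\smallskip
\noindent{\bf Arithmeticity:} In Parts a) and b) it serves only to provide the finiteness properties and the groups $A_y$. For instance, one may take $\Delta$ to be a point in Proposition~\ref{small}. The same proof then shows that $b_k$ and $t_k$ are sublinear along Farber sequences in any group of type $F_{k+1}$ with an infinite amenable normal subgroup.

\smallskip
\noindent{\bf The conditions in the supplement:} A Borel subgroup of a split Kac--Moody group over $\Fq$ fixes a chamber of one half of the twin building, and so it preserves a codistance on the other half. Up to a constant factor, the series in the supplement is $\sum_{w\in W}q^{-l(w)}$, which converges if $q\geq|I|$. The Borel subgroup is finitely generated if the diagram is $2$-spherical and $q\geq4$ \cite{AM97}. It is of type $F_{n-1}$ if the diagram is $n$-spherical, has no subdiagram of type $F_4$, $E_6$, $E_7$ or $E_8$, and $q$ is sufficiently large \cite{Ab04}.

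\end{document}
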